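\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newcounter{introcounter}
\renewcommand{\theintrocounter}{\Alph{introcounter}}
\theoremstyle{plain}
\newtheorem{introthm}[introcounter]{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sF}{\mathcal F}
\newcommand{\sC}{\mathcal C}
\newcommand{\sN}{\mathcal N}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Kinf}{K^{\mathrm{inf}}}
\newcommand{\KSel}{K^{\mathrm{Sel}}}
\newcommand{\dSch}{\mathbf{dSch}}
\DeclareMathOperator{\Spec}{Spec}
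\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\prolim}[1]{\text{``}\lim_{#1}\text{''}\,}
\numberwithin{equation}{section}

\begin{document}

\title{Algebraic $K$-theory and descent for proper morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the proper morphisms of noetherian schemes along which algebraic $K$-theory satisfies universal descent for the derived \v{C}ech nerve. They are those whose fibres all carry coherent sheaves with coprime Euler characteristics. It follows that rational and Selmer $K$-theory descend exactly along $h$-covers, and that on derived schemes $K$-theory is a cdh-sheaf whose hypercompletion is homotopy $K$-theory.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon Y\to X$ be a morphism of noetherian schemes. For a quasi-compact, quasi-separated derived scheme $S$ over $X$, let
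\[
Y_S^{[n]}=S\times_X Y\times_X\cdots\times_X Y \qquad (n+1 \text{ factors } Y)
\]
be the derived fibre product. We say that $K$-theory \emph{descends along $f$} if the map
\begin{equation}\label{eq.descent}
K(S)\to \Tot K(Y_S^{[\bullet]})
\end{equation}
is an equivalence for every such $S$. In that case there is a spectral sequence
\[
E_1^{pq}=K_{-q}(Y_X^{[p]})\ \Rightarrow\ K_{-p-q}(X).
\]
This paper is about the question of which morphisms have this property.

For the categories from which $K$-theory is built there is no obstruction: perfect complexes descend along every proper surjection \cite{HLP}, \cite[Sec.~11]{BS}. For $K$-theory, descent already fails for finite Galois extensions of fields. Thomason \cite{Tho} showed that \'etale descent is restored by a periodic localization, and Clausen--Mathew--Naumann--Noel \cite{CMNN} extended this to finite flat covers by means of transfers. Homotopy $K$-theory $KH$ satisfies cdh-descent, by Cisinski \cite{Cis}.

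The basic result for $K$-theory itself is due to Kerz, Strunk and Tamme \cite{KST}. An abstract blow-up square gives a Mayer--Vietoris sequence once the centre and the exceptional locus are replaced by the pro-systems of their thickenings. Kelly--Saito--Tamme \cite{KeST} extended this to derived schemes. These theorems concern morphisms that are isomorphisms away from a closed subset.

For a general proper morphism the answer depends on a single numerical invariant of the fibres. For a proper scheme $Z$ over a field $k$ put
\[
\ind(Z)=\gcd\{\chi(Z,\sF)\mid \sF \text{ a coherent sheaf on } Z\},
\]
where Euler characteristics are taken over $k$. This is the top index of Esnault--Levine--Wittenberg \cite{ELW}, \cite{Kol}. It divides the degree of every closed point, and it is $0$ only if $Z$ is empty. For a subring $\Lambda\subseteq\Q$ write $K_\Lambda=K\otimes\Lambda$.

\begin{introthm}\label{thm.main}
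Let $f\colon Y\to X$ be a proper morphism of noetherian schemes and let $\Lambda\subseteq \Q$ be a subring. The following are equivalent.
\begin{itemize}
\item[(i)] For every point $x\in X$ the integer $\ind(Y_x)$ is a unit in $\Lambda$.
\item[(ii)] $K_\Lambda$ descends along $f$.
\item[(iii)] For every $S$ over $X$ and every $i\in\Z$ the map
\[
K_i(S)\otimes\Lambda\to\prolim{n}\pi_i\Tot_n K_\Lambda(Y_S^{[\bullet]})
\]
is an isomorphism of pro-groups.
\end{itemize}
\end{introthm}

The main case is $\Lambda=\Z$. No flatness, regularity or excellence is assumed, and there is no restriction on the characteristic. Here are some instances.
\begin{itemize}
\item[(a)] If $\tilde X\to X$ is an abstract blow-up with centre $Z$, then $K$ descends along $Z\amalg\tilde X\to X$. This is the \v{C}ech counterpart of \cite[Thm.~A]{KST}.
\item[(b)] $K$ descends along every proper morphism each of whose fibres has a zero-cycle of degree one, or is a Severi--Brauer variety, or is a hypersurface of degree at most $N$ in $\P^N$. Which case occurs may vary from point to point.
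\item[(c)] $K$ descends along a smooth projective curve of genus one over a field if and only if the curve has a rational point.
\item[(d)] $K$ does not descend along the normalization of $\Spec \mathbb R[x,y]/(x^2+y^2)$, since the fibre over the origin has index $2$.
\end{itemize}
Derived fibre products are essential here. The ordinary \v{C}ech nerve of $\Spec k\to\Spec k[\varepsilon]/(\varepsilon^2)$ is constant, so it does not compute $K(k[\varepsilon]/(\varepsilon^2))$.

For rational $K$-theory we can drop the properness assumption. The same holds for Selmer $K$-theory $\KSel$, the variant of \'etale $K$-theory studied in \cite{CM}. Recall that an \emph{$h$-cover} is a universally submersive morphism of finite type, for example an alteration.

\begin{introthm}\label{thm.h}
For a morphism $f$ of finite type between noetherian schemes the following are equivalent.
\begin{itemize}
\item[(i)] $f$ is an $h$-cover.
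\item[(ii)] $K_\Q$ descends along $f$.
\item[(iii)] $\KSel$ descends along $f$.
\end{itemize}
\end{introthm}

On ordinary schemes of finite type over a noetherian base of finite dimension, the cdh-sheafification of $K$-theory is $KH$ \cite[Thm.~6.3]{KST}. On derived schemes the difference between $K$ and $KH$ turns out to be the difference between descent and hyperdescent. Let $\dSch_X^{\mathrm{cdh}}$ be the site of noetherian derived $X$-schemes whose underlying schemes are separated and of finite type over $X$. A finite family is a covering if it induces a cdh-covering of the underlying schemes.

\begin{introthm}\label{thm.cdh}
Let $X$ be a noetherian scheme of finite dimension. Then non-connective $K$-theory is a sheaf on $\dSch_X^{\mathrm{cdh}}$. It is the sheafification of connective $K$-theory, and its hypercompletion is $KH$.
\end{introthm}

Kelly and Saito \cite{KS} obtained $K$-theory as a sheafification of connective $K$-theory by introducing a new topology, the procdh topology. Theorem~\ref{thm.cdh} is an analogue of their result that keeps the usual cdh-coverings.

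The scope of these results is limited. They classify descent morphisms, but we derive no consequence comparable to Weibel's conjecture, which was the application in \cite{KST}. With integral coefficients we do not classify non-proper morphisms. Also, case (a) is a short deduction from known theorems and may be familiar to experts. It uses \cite[App.~A]{LT}, which builds on \cite{KST}, so it is not an independent proof of pro-descent. To our knowledge the new points are the criterion (i), its necessity, and the uniformity statement in Step~2 below.

\subsection*{Overview}

The proof of Theorem~\ref{thm.main} has four steps.
\begin{itemize}
\item[\it Step 1.] Topological cyclic homology descends along every $h$-cover. By the cyclotomic trace, $K$ then descends along proper morphisms all of whose fibres have rational points (Corollary~\ref{cor.cd}).
\item[\it Step 2.] Whenever $K_\Lambda$ descends along a morphism with affine target, the $\Tot$-tower is pro-constant in each degree, with a bound that is independent of the affine base change (Proposition~\ref{prop.uniform}).
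\item[\it Step 3.] Under condition (i), the given sheaves on the fibres can be made flat over a cover as in Step~1. Transfers then give (ii).
\item[\it Step 4.] Conversely, let $Z\subseteq\P^N_k$ be closed with complement $U$. The class of a rational point of $(\P^N_k)^{m+1}$ restricts to an element of $K_0(U^{m+1})$ that lies deep in the descent filtration. By Step~2 it vanishes for large $m$, and this forces $\ind(Z)$ to be a unit.
\end{itemize}

Section~\ref{sec.prelim} fixes the formalism and states the results we quote. Steps 1 and 2 occupy Sections~\ref{sec.tc} and~\ref{sec.uniform}, and Steps 3 and 4 occupy Section~\ref{sec.proof}. Theorems~\ref{thm.h} and~\ref{thm.cdh} are deduced in Section~\ref{sec.app}.

\subsection*{Notation}

Derived schemes are modelled on simplicial commutative rings and are always quasi-compact and quasi-separated. The underlying scheme of $S$ is $tS$. All fibre products are derived, except that $Y_x$ denotes the ordinary fibre. Presheaves take values in spectra, and $K$ is non-connective $K$-theory. A morphism of schemes $Y\to X$ is \emph{completely decomposed} if $Y_x$ has a $k(x)$-rational point for every $x\in X$.

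\section{Derived schemes and descent}\label{sec.prelim}

\subsection{Descent along a morphism}

Let $f\colon Y\to X$ be a morphism of derived schemes and let $E$ be a presheaf on derived $X$-schemes. For $S$ over $X$ and $n\ge 0$ put
\[
E^f_n(S)=\fib\bigl(E(S)\to\Tot_n E(Y_S^{[\bullet]})\bigr).
\]
By \cite[Lem.~1.2.4.17]{HA} this is the total fibre of the cube
\begin{equation}\label{eq.cube}
J\mapsto E(S\times_X Y^J),\qquad J\subseteq\{0,\dots,n\},
\end{equation}
where $Y^J$ is the $J$-fold fibre power over $X$. In particular it is a finite limit.

\begin{defn}
The presheaf $E$ \emph{descends along $f$} if $\lim_n E^f_n(S)\simeq 0$ for every derived scheme $S$ over $X$.
\end{defn}

The condition is stable under base change of $f$. The presheaves that satisfy it are closed under limits, extensions and retracts. The next lemma is standard; compare \cite[Sec.~3.1]{LZ}.

\begin{lem}\label{lem.formal}
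Let $g\colon Z\to Y$ and $h\colon W\to X$ be further morphisms.
\begin{itemize}
\item[(i)] If $f$ has a section, then $E$ descends along $f$. If $h$ factors through $f$, then $E(-\times_X W)$ descends along $f$.
\item[(ii)] If $E$ descends along $h$ and along $W\times_XY\to W$, then it descends along $f$.
\item[(iii)] If $E$ descends along $fg$, then it descends along $f$.
\item[(iv)] If $E$ descends along $f$ and along $g$, then it descends along $fg$.
\end{itemize}
\end{lem}

\begin{proof}
A section splits the augmented \v{C}ech nerve, which gives both parts of (i). In the situation of (ii) we have
\[
E(S)\simeq\lim_{[m]}E(W_S^{[m]})\simeq\lim_{[m],[n]}E(W_S^{[m]}\times_SY_S^{[n]})\simeq\lim_{[n]}E(Y_S^{[n]}).
\]
For (iii), apply (i) and (ii) with $h=fg$. For (iv), note that $g$ factors through the projection $Y\times_XZ\to Y$. By (iii), $E$ descends along this projection, which is the base change of $fg$ along $f$. Now apply (ii).
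\end{proof}

\subsection{Localizing invariants}\label{subsec.quoted}

As in \cite{LT}, a \emph{localizing invariant} is a functor from small stable $\infty$-categories to spectra that sends exact sequences to fibre sequences. It need not preserve filtered colimits. We write $E(S)=E(\Perf(S))$.

Every localizing invariant is a Nisnevich sheaf on derived schemes \cite[App.~A]{CMNN}. Hence each $E^f_n$ satisfies Mayer--Vietoris for open coverings. To check descent along $f$ it therefore suffices to consider affine $S$ that map into a member of a given open covering of $X$.

The invariant $E$ is \emph{truncating} if $E(A)\simeq E(\pi_0A)$ for all connective ring spectra $A$. In that case $E(S)\simeq E(tS)$. We use the following results.

\begin{thm}[{\cite[Thm.~7.0.0.2]{DGM}; see also \cite[Sec.~3]{LT}}]\label{thm.dgm}
The fibre $\Kinf$ of the integral cyclotomic trace $K\to\TC$ is truncating.
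\end{thm}

\begin{thm}[{\cite[Cor.~3.5, Thm.~A.2]{LT}}]\label{thm.lt}
A truncating invariant inverts closed immersions defined by nilpotent ideals. It sends finitely presented abstract blow-up squares of quasi-compact, quasi-separated schemes to cartesian squares.
\end{thm}

An $E_\infty$-algebra $B$ over $R$ is \emph{descendable} \cite{Mat} if $R$ lies in the thick subcategory of $\Mod(R)$ generated by the $B$-modules.

\begin{thm}[{\cite[Sec.~11.2]{BS}}]\label{thm.bs}
If $R$ is a noetherian ring and $Y\to\Spec R$ is an $h$-cover, then $R\Gamma(Y,\sO_Y)$ is a descendable $R$-algebra.
\end{thm}

\section{Descent for completely decomposed morphisms}\label{sec.tc}

\subsection{Topological cyclic homology}

The proof of the following proposition adapts the Postnikov argument for flat descent in \cite[Sec.~3]{BMS}. Case (ii) goes back to Dundas--Rognes \cite{DR}.

\begin{prop}\label{prop.tc}
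$\TC$ descends along $f\colon Y\to X$ in each of the following cases.
\begin{itemize}
\item[(i)] $f$ is an $h$-cover of noetherian schemes.
\item[(ii)] $X$ is any derived scheme and $f$ is the inclusion of $Y=tX$.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $X=\Spec R$ and $S=\Spec A$ are affine. Let $\T$ be the circle group. By \cite[Sec.~II.4]{NS} there is a natural fibre sequence
\[
\TC\to\THH^{h\T}\to\prod_p(\THH^{tC_p})^{h\T}.
\]
So it suffices to treat $G\circ\THH$, where $G$ is one of the exact functors $(-)^{h\T}$ and $((-)^{tC_p})^{h\T}$. These functors have the following property.
\begin{itemize}
\item[$(*)$] If the connectivity of the terms of a tower $(M_j)$ tends to infinity, then $\lim_jG(M_j)\simeq0$.
\end{itemize}
Indeed, homotopy fixed points preserve limits and homotopy orbits preserve connectivity.

Put $H=\THH(A)$ and $H'=\THH(S\times_XY)$. Let $\sC$ be the symmetric monoidal $\infty$-category of $H$-modules in spectra with $\T$-action. Then $H'$ is a commutative algebra in $\sC$. It is bounded below, being a finite limit of connective spectra.

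The functor $\THH$ preserves pushouts of $E_\infty$-rings. By Mayer--Vietoris it follows that $\THH(Y_S^{[\bullet]})$ is the Amitsur complex of $H'$ in $\sC$. Put $I=\fib(H\to H')$. By \cite[Prop.~2.14]{MNN} the tower $(\THH^f_n(S))_n$ is the tower of tensor powers $(I^{\otimes(n+1)})_n$ in $\sC$. Thus we have to prove
\begin{equation}\label{eq.goal}
\lim_nG(I^{\otimes n})\simeq 0 .
\end{equation}

In case (ii) the map $A\to A\otimes_R\pi_0R$ has $1$-connective fibre. Hence $I$ is $1$-connective, and \eqref{eq.goal} follows from $(*)$.

In case (i) let $\sN\subseteq\sC$ be the thick subcategory of those $M$ for which the tower $(M\otimes I^{\otimes n})_n$ is pro-zero. It contains every $H'$-module $M$, because $M\to M\otimes H'$ then has a retraction and so $M\otimes I\to M$ is null.

Put $B=R\Gamma(Y,\sO_Y)$. The natural augmentation of $\THH$ of a commutative ring gives compatible equivariant ring maps $H\to A$ and $H'\to A\otimes_RB$, with trivial actions on the targets. Restriction of scalars is therefore an exact functor $\Mod(A)\to\sC$ that sends $A\otimes_RB$-modules to $H'$-modules. By Theorem~\ref{thm.bs} the $A\otimes_RB$-modules generate $\Mod(A)$ as a thick subcategory. So every $A$-module gives an object of $\sN$.

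Each Postnikov layer of $H$ is a shift of a discrete module over $\pi_0H=\pi_0A$, on which the connected group $\T$ acts trivially. Hence $\tau_{\le j}H\in\sN$ for all $j$. For fixed $n$ the module $I^{\otimes n}$ is bounded below, so $(*)$ applies to the tower $(\tau_{>j}H\otimes I^{\otimes n})_j$. We obtain
\[
\lim_nG(I^{\otimes n})\simeq\lim_n\lim_jG(\tau_{\le j}H\otimes I^{\otimes n})\simeq\lim_j\lim_nG(\tau_{\le j}H\otimes I^{\otimes n})\simeq0. \qedhere
\]
\end{proof}

\subsection{Truncating invariants}

\begin{lem}\label{lem.trunc}
A truncating invariant $E$ descends along every proper, completely decomposed morphism $f\colon Y\to X$ of noetherian schemes.
\end{lem}

\begin{proof}
For an $X$-scheme $W$ write $E_W=E(-\times_XW)$. We show by noetherian induction that $E_Z$ descends along $f$ for every closed subscheme $Z\subseteq X$. This is clear for $Z=\emptyset$. By Theorem~\ref{thm.lt} we have $E_Z\simeq E_{Z_{\rm red}}$, so we may assume that $Z$ is reduced and non-empty.

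A rational point of the fibre over a generic point of $Z$ extends to a section of $t(Z\times_XY)\to Z$ over a non-empty open subset $U\subseteq Z$. Let $\tilde Z$ be the schematic closure of this section. Then $\tilde Z\to Z$ is proper and is an isomorphism over $U$. Put $Z'=(Z\setminus U)_{\rm red}$ and $D=t(\tilde Z\times_ZZ')$. Every ordinary base change of the resulting abstract blow-up square is finitely presented, so Theorem~\ref{thm.lt} gives
\[
E_Z\simeq E_{\tilde Z}\times_{E_D}E_{Z'}.
\]
The presheaves $E_{\tilde Z}$ and $E_D$ descend along $f$ by Lemma~\ref{lem.formal}(i), and $E_{Z'}$ does so by induction.
\end{proof}

\begin{cor}\label{cor.cd}
$K$ descends along every proper, completely decomposed morphism of noetherian schemes. It also descends along $tX\to X$ for every derived scheme $X$.
\end{cor}

\begin{proof}
Use the fibre sequence $\Kinf\to K\to\TC$. Proposition~\ref{prop.tc} treats $\TC$ in both cases. The invariant $\Kinf$ is truncating by Theorem~\ref{thm.dgm}. So Lemma~\ref{lem.trunc} treats it in the first case, and in the second case it sends the augmented \v{C}ech nerve to a constant diagram.
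\end{proof}

\section{Uniform convergence}\label{sec.uniform}

Descent is required after every base change, and one affine scheme can hold infinitely many others as open and closed subschemes. This forces a uniform bound. The algebraic part of the argument is modelled on Emmanouil's characterization of the Mittag-Leffler condition by direct sums \cite{Emm}.

\begin{prop}\label{prop.uniform}
Let $f\colon Y\to X=\Spec R$ be a morphism of derived schemes along which $E=K_\Lambda$ descends. For all $i\in\Z$ and $n\ge0$ there is an $m\ge n$ such that the map
\[
\pi_iE^f_m(S)\to\pi_iE^f_n(S)
\]
is zero for every affine derived scheme $S$ over $X$.
\end{prop}

\begin{proof}
Suppose not. For each $m\ge n$ choose $S_m=\Spec A_m$ and an element $x_m\in\pi_iE^f_m(S_m)$ with non-zero image in $\pi_iE^f_n(S_m)$. Consider the $R$-algebra
\[
A=\colim_r\ (R\times A_n\times\dots\times A_r).
\]
Each transition map is the identity on the old factors, and its new component is the projection to $R$ followed by $R\to A_{r+1}$. The projections to $R$ induce a map $A\to R$.

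$K$-theory of derived rings preserves finite products and filtered colimits. Together with Mayer--Vietoris, this gives an equivalence
\[
\fib\bigl(E(W\times_X\Spec A)\to E(W)\bigr)\simeq\bigoplus_{m\ge n}E(W\times_XS_m),
\]
natural in the derived $X$-scheme $W$. Since $E^f_r$ is a finite limit, we get an equivalence of towers in $r$,
\[
\fib\bigl(E^f_r(\Spec A)\to E^f_r(X)\bigr)\simeq\bigoplus_{m\ge n}E^f_r(S_m).
\]
By assumption the limit of the left side vanishes.

Put $M^{(m)}_r=\pi_iE^f_r(S_m)$ and $M_r=\bigoplus_mM^{(m)}_r$, and write $\rho$ for the transition maps. By the Milnor sequences, $\lim_rM_r=\lim^1_rM_r=0$. In other words the map
\[
\delta\colon\prod_rM_r\to\prod_rM_r,\qquad\delta(y)_r=y_r-\rho(y_{r+1}),
\]
is bijective. Choose $y$ such that $\delta(y)_r=x_r\in M_r^{(r)}$ for $r\ge n$ and $\delta(y)_r=0$ for $r<n$.

Fix $m\ge n$ and let $y^{(m)}\in\prod_rM^{(m)}_r$ be the $m$-th component of $y$. Then $\delta(y^{(m)})$ has the entry $x_m$ in position $m$ and zero elsewhere. The sequence with entries $\rho^{m-r}(x_m)$ for $r\le m$ and zero for $r>m$ has the same image under $\delta$. As $\delta$ is injective, it follows that $y^{(m)}_n=\rho^{m-n}(x_m)\neq0$. So $y_n$ has infinitely many non-zero components, which is impossible in a direct sum.
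\end{proof}

\begin{cor}\label{cor.pro}
Let $f\colon Y\to X$ be any morphism of derived schemes.
\begin{itemize}
\item[(i)] $E=K_\Lambda$ descends along $f$ if and only if $\prolim{n}\pi_iE^f_n(S)=0$ for all $i$ and all $S$ over $X$.
\item[(ii)] If $K$ descends along $f$, then so does $K_\Lambda$. In particular, Corollary~\ref{cor.cd} holds for $K_\Lambda$.
\end{itemize}
\end{cor}

\begin{proof}
In (i) the condition is sufficient by the Milnor sequence. Conversely, descent implies the condition for affine $S$, by Proposition~\ref{prop.uniform} applied to $S\times_XY\to S$. The general case follows by Mayer--Vietoris, because pro-zero towers of abelian groups form a Serre subcategory. The condition in (i) is preserved by tensoring with $\Lambda$, which gives (ii).
\end{proof}

\section{Proof of the main theorem}\label{sec.proof}

Conditions (ii) and (iii) of Theorem~\ref{thm.main} are equivalent by Corollary~\ref{cor.pro}(i). It remains to compare them with condition (i).

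\subsection{Sufficiency of the index condition}

\begin{lem}\label{lem.transfer}
Let $g\colon P\to T$ be a proper morphism of noetherian schemes. Let $\sF_1,\dots,\sF_r$ be coherent sheaves on $P$ that are flat over $T$. Assume that their Euler characteristics on the fibres are constants $\chi_1,\dots,\chi_r$ that generate the unit ideal of $\Lambda$. Then every localizing invariant $E$ with $E\simeq E\otimes\Lambda$ descends along $g$.
\end{lem}

\begin{proof}
By \cite[Tag 0B91]{Stacks} the functor $Rg_*(\sF_j\otimes-)$ sends $\Perf(P)$ to $\Perf(T)$. It is $\Perf(T)$-linear by the projection formula. The assertion is local on $T$, so we may assume that $T$ is affine and that each $Q_j=Rg_*\sF_j$ is a bounded complex of finite free modules. The alternating sum of their ranks is $\chi_j$.

For $S$ over $T$ we have $\Perf(S\times_TP)\simeq\Perf(S)\otimes_{\Perf(T)}\Perf(P)$; see \cite{BFN} and \cite[Sec.~9.4]{SAG}. The above functors therefore induce maps of presheaves
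\[
\tau_j\colon E(-\times_TP)\to E(-).
\]
The composite $\tau_jg^*$ is induced by the $\Perf(T)$-linear endofunctor $Q_j\otimes-$ of $\Perf(T)$. By additivity, applied to the filtration of $Q_j$ by its terms, it is homotopic to multiplication by $\chi_j$ as a map of presheaves.

Choose $\lambda_j\in\Lambda$ with $\sum\lambda_j\chi_j=1$. Then $\sum\lambda_j\tau_j$ exhibits $E$ as a retract of $E(-\times_TP)$. The latter descends along $g$ by Lemma~\ref{lem.formal}(i).
\end{proof}

\begin{lem}\label{lem.flatten}
Assume condition {\rm(i)} of Theorem~\ref{thm.main}. There is a proper, completely decomposed morphism $T\to X$ such that, over each connected component of $T$, the morphism $t(T\times_XY)\to T$ satisfies the hypothesis of Lemma~\ref{lem.transfer}.
\end{lem}

\begin{proof}
We use noetherian induction and may assume that $X$ is reduced and non-empty. Let $Z$ be an irreducible component with generic point $\eta$. Choose finitely many coherent sheaves on $Y_\eta$ whose Euler characteristics generate the unit ideal of $\Lambda$, and extend them to coherent sheaves on $t(Z\times_XY)$. They are flat over some neighbourhood $U\subseteq Z$ of $\eta$ that is open in $X$.

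By Raynaud--Gruson \cite[Thm.~5.2.2]{RG} there is a blow-up $T_1\to Z$ with centre outside $U$ over which their strict transforms are flat. As $T_1$ is integral, the Euler characteristics of these transforms on the fibres are constant, and they agree with the chosen ones. Take $T=T_1\amalg T_2$, where $T_2\to (X\setminus U)_{\rm red}$ is given by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}, {\rm (i)$\Rightarrow$(ii)}]
Take $T$ as in Lemma~\ref{lem.flatten} and put $P=t(T\times_XY)$. Then $K_\Lambda$ descends along $T\to X$ by Corollary~\ref{cor.pro}(ii), and along $P\to T$ by Lemma~\ref{lem.transfer}. The composite $P\to X$ factors through $f$. We conclude by Lemma~\ref{lem.formal}(iv) and (iii).
\end{proof}

\subsection{Necessity of the index condition}

\begin{prop}\label{prop.field}
Let $Z$ be a projective scheme over a field $k$. If $K_\Lambda$ descends along $Z\to\Spec k$, then $\ind(Z)$ is a unit in $\Lambda$.
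\end{prop}

\begin{proof}
Embed $Z$ in $P=\P^N_k$, with homogeneous coordinates $x_0,\dots,x_N$. Put
\[
U=P\setminus Z,\qquad W_j=Z\cap\{x_j\ne0\},\qquad W=\coprod_jW_j .
\]
Since $W\to Z$ is a Zariski covering, $K_\Lambda$ descends along $w\colon W\to\Spec k$. Let
\[
z=(1-[\sO(-1)])^N\in K_0(P)
\]
be the class of a rational point, and let $z_m\in K_0(P^{m+1})$ be its $(m+1)$-fold exterior product. Then $\chi(z_m)=1$.

\begin{claim}\label{claim.lift}
The restriction of $z_m$ to $U^{m+1}$ lies in the image of the map $\pi_0K^w_m(U^{m+1})\to K_0(U^{m+1})$.
\end{claim}

We first treat $m=0$. Let $a_i$ be the function $x_i/x_j$ on $W_j$. The $N$ sections $x_i-a_ix_j$, for $i\ne j$, of $\sO(1)$ on $P\times W_j$ cut out the graph of $W_j\to P$. This graph is disjoint from $U\times W_j$. So the Koszul complex of these sections, whose class is the pullback of $z$, is acyclic on $U\times W_j$. Hence $z|_U$ lifts to an element
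\[
\tilde z\in\pi_0\fib\bigl(K(U)\to K(U\times W)\bigr).
\]

Now let $m$ be arbitrary. Since $K$ is a presheaf of $E_\infty$-rings \cite{BGT}, exterior products define a map from the cube
\[
\bigl(K(U)\to K(U\times W)\bigr)^{\otimes(m+1)}
\]
to the cube $J\mapsto K(U^{m+1}\times W^J)$. The total fibre of the first cube is the tensor product of the fibres. The total fibre of the second is $K^w_m(U^{m+1})$, by \eqref{eq.cube}. The image of $\tilde z^{\otimes(m+1)}$ is the required lift, and the claim is proved.

\smallskip

By Proposition~\ref{prop.uniform} there is an $m$ such that the map
\[
\pi_0K^w_m(S)\otimes\Lambda\to K_0(S)\otimes\Lambda
\]
is zero for all affine $k$-schemes $S$. For this $m$, Jouanolou's device gives an affine scheme $S$ that is a torsor under a vector bundle on $U^{m+1}$. As $U^{m+1}$ is regular, pullback is an isomorphism $K_0(U^{m+1})\cong K_0(S)$. By Claim~\ref{claim.lift}, $z_m$ therefore vanishes in $K_0(U^{m+1})\otimes\Lambda$.

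Let $D=P^{m+1}\setminus U^{m+1}$, with its reduced structure. By the localization sequence, $z_m$ comes from $G_0(D)\otimes\Lambda$. The group $G_0(D)$ is generated by the classes $[\sO_V]$ of integral closed subschemes $V\subseteq D$. Each such $V$ is mapped into $Z$ by one of the projections $q\colon P^{m+1}\to P$. Thus
\[
\chi(V,\sO_V)=\sum_i(-1)^i\chi(Z,R^iq_*\sO_V)
\]
is divisible by $\ind(Z)$. It follows that $1=\chi(z_m)\in\ind(Z)\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}, {\rm (ii)$\Rightarrow$(i)}]
Let $x\in X$ and $k=k(x)$. By Chow's lemma and noetherian induction there is a projective $k$-scheme $Z$ with a completely decomposed morphism $Z\to Y_x$; see \cite[Lem.~18.3]{Ful}. Consider the morphisms
\[
Z\to Y_x=t(Y\times_X\Spec k)\to Y\times_X\Spec k\to\Spec k .
\]
$K_\Lambda$ descends along the first two by Corollary~\ref{cor.pro}(ii), and along the third by assumption. So it descends along the composite, and Proposition~\ref{prop.field} shows that $\ind(Z)$ is a unit in $\Lambda$. Pushforward preserves Euler characteristics, so $\ind(Y_x)$ divides $\ind(Z)$.
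\end{proof}

\section{Applications}\label{sec.app}

\subsection{Descent for $h$-covers}

Let $L_1$ be Bousfield localization at complex topological $K$-theory. By definition $\KSel=L_1K\times_{L_1\TC}\TC$; see \cite{CM}. So there is a fibre sequence
\begin{equation}\label{eq.sel}
L_1\Kinf\to\KSel\to\TC,
\end{equation}
and $K\to\KSel$ is a rational equivalence.

We use the following case of the descent theorem of \cite[Sec.~5]{CMNN}: for any prime $p$, the $K(1)$-localization at $p$ of a localizing invariant satisfies \v{C}ech descent for every map $A\to B$ of $E_\infty$-rings such that $B$ is a free $A$-module of finite positive rank.

\begin{proof}[Proof of Theorem~\ref{thm.h}]
Assume (i). Every $h$-cover is refined by a Zariski covering followed by a proper surjection \cite[Thm.~3.12]{Ryd}. By Lemma~\ref{lem.formal} we may thus assume that $f\colon Y\to X$ is proper and surjective. Then (ii) is Theorem~\ref{thm.main} for $\Lambda=\Q$.

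For (iii) it suffices to treat $L_1\Kinf$, by \eqref{eq.sel} and Proposition~\ref{prop.tc}. Repeat the proof of Lemma~\ref{lem.flatten}, this time flattening the closure of a closed point of $Y_\eta$. This gives a proper, completely decomposed morphism $T\to X$ and a finite flat surjection $P\to T$ such that $P\to X$ factors through $f$. The truncating invariant $L_1\Kinf$ descends along $T\to X$ by Lemma~\ref{lem.trunc}. For $P\to T$ we use the arithmetic square, which expresses $L_1\Kinf$ as the pullback of
\[
\Kinf\otimes\Q\longrightarrow\Bigl(\prod_pL_{K(1)}\Kinf\Bigr)\otimes\Q\longleftarrow\prod_pL_{K(1)}\Kinf .
\]
The two rational terms descend along $P\to T$ by Lemma~\ref{lem.transfer}. The third does so by the theorem just quoted, applied locally on $T$. This proves (iii).

Conversely, let $E$ be $K_\Q$ or $\KSel$, and assume that $E$ descends along $f$. Since $E$ does not vanish on any field, $f$ is surjective. Suppose that $f$ is not an $h$-cover. By the valuative criterion \cite[Sec.~2]{Ryd} there is a discrete valuation ring $V$ and a morphism $S=\Spec V\to X$ such that $S\times_XY\to S$ is not submersive. This means that the preimage $Y''$ of the closed point is open. Thus $S\times_XY=Y'\amalg Y''$, where $Y'$ is the generic fibre and both parts are non-empty.

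As $Y'\times_SY''=\emptyset$, the \v{C}ech nerve is the disjoint union of the nerves of $Y'$ and $Y''$ over $S$. Its totalization is therefore a product of two factors. By descent there is an element of $\pi_0E(S)$ that restricts to $1$ on $Y'$ and to $0$ on $Y''$. But $\pi_0E(S)\otimes\Q=K_0(V)\otimes\Q=\Q$, so every element has the same rank at all points. This is a contradiction.
\end{proof}

\subsection{$K$-theory as a cdh-sheaf}

We extend $KH$ to derived schemes by $KH(S)=KH(tS)$. The input from \cite[Thm.~6.3]{KST} and its proof is the following, for the ordinary cdh-site over $X$: the presheaf $KH$ is a hypercomplete sheaf, the map $K_i\to KH_i$ becomes an isomorphism after sheafification for all $i$, and $K_i$ has zero sheafification for $i<0$.

\begin{proof}[Proof of Theorem~\ref{thm.cdh}]
Let $Y\to S$ be a covering in $\dSch_X^{\mathrm{cdh}}$. By the definition of the cdh-topology, $tY\to tS$ is refined by a finite composite $W\to tS$ of Nisnevich coverings and proper, completely decomposed morphisms. By Corollary~\ref{cor.cd} and Lemma~\ref{lem.formal}, $K$ descends along $W\to tS\to S$, and hence along $Y\to S$. It also sends finite disjoint unions to products. Therefore it is a sheaf \cite[Prop.~A.3.3.1]{SAG}.

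Every object $S$ is covered by the ordinary scheme $tS$. So the two statements on sheafifications recalled above remain true on $\dSch_X^{\mathrm{cdh}}$. The sheafification of $\tau_{<0}K$ is thus bounded above and has vanishing homotopy sheaves, so it is zero. Hence $K$ is the sheafification of $\tau_{\ge0}K$.

Finally, the functor $t$ preserves finite limits and coverings. So $F\mapsto F\circ t$ is the direct image functor of a geometric morphism. It preserves hypercomplete sheaves, because its left adjoint preserves $\infty$-connective maps. Thus $KH$ is a hypercomplete sheaf on $\dSch_X^{\mathrm{cdh}}$. The map $K\to KH$ is an isomorphism on homotopy sheaves, so it is the hypercompletion.
\end{proof}

\end{document}
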